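\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}

\title{\bf Sharp asymptotics at the critical mass\\
for the Fokker--Planck equation of a three-dimensional Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Kaniadakis--Quarati equation
$\partial_tf=\Delta f+\dv(vf(1+f))$ in $\R^3$ at and above its critical mass $M_c$.
In 2006, Sopik, Sire and Chavanis predicted by formal asymptotics that at the critical
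point the chemical potential vanishes at a universal exponential rate, and that the
condensation time diverges logarithmically as this point is approached.

We prove these predictions and determine when they apply, for data with a Gaussian
upper bound and no symmetry. At mass $M_c$ the dynamics is decided by the sign of one
number $\kappa$, which is nonzero for an open and dense set of data. If $\kappa>0$,
the solution is eventually smooth and blows up in infinite time, with
$\|f(t)\|_\infty\sim32\pi^4\kappa^{-2}e^{2\lambda t}$. This is the case for the
Maxwellian. If $\kappa<0$, a condensate of mass $\sim|\kappa|e^{-\lambda t}$ is present
at all large times. The exponent $\lambda$ is the optimal constant in a Hardy--Poincar\'e
inequality with a singular weight. Near a critical datum with $\kappa>0$, a gas of mass
$M>M_c$ condenses at time $\lambda^{-1}\log\frac{\kappa}{M-M_c}+o(1)$.

The proof is a linearised entropy method, driven by a bound on the relative error
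outside a shrinking core.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the large-time behaviour of the Cauchy problem
\begin{equation}\tag{KQ}\label{KQ}
\begin{cases}
\partial_tf=\Delta f+\dv\big(v\,h(f)\big),& t>0,\ v\in\R^3,\\
f(0,v)=f_0(v)\ge0,& v\in\R^3,
\end{cases}
\qquad h(s):=s(1+s).
\end{equation}
Kaniadakis and Quarati \cite{KQ} proposed it as a model for bosons in a heat bath.
Its zero-flux equilibria are the Bose--Einstein distributions
\[
F_\theta(v)=\frac1{e^{|v|^2/2+\theta}-1},\qquad\theta\ge0,
\]
where $-\theta$ is the chemical potential. The largest one, $F:=F_0$, behaves like
$2|v|^{-2}$ at the origin and has finite mass
\[
M_c:=\int F\,dv=(2\pi)^{3/2}\zeta(3/2).
\]
For masses $M>M_c$ the minimiser of the free energy is $F\,dv+(M-M_c)\delta_0$,
see \cite{BGT}. The Dirac mass is called the \emph{condensate}.

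In dimensions one and two there is no critical mass, and solutions are global
\cite{CRS,CCLR}. In dimension three they may blow up in finite time \cite{Tos}.
Hopf \cite{Hopf} continued them past blow-up as measures of constant mass $M$,
\[
\mu_t=f(t)\,dv+a(t)\,\delta_0 .
\]
These are the solutions considered here (see Section~\ref{sec:sol}). For isotropic data
she proved convergence to the minimiser, without a rate. Thus a condensate eventually
forms if $M>M_c$, and is eventually absent if $M<M_c$. The borderline case is not decided
by this result. We work with the classes of data
\[
\G_A:=\{f_0:\ 0\le f_0\le Ae^{-|v|^2/2}\},\qquad\G:=\bigcup_{A\ge1}\G_A .
\]

\subsection{The critical mass: $M=M_c$}

At mass $M_c$ the equilibrium is unbounded but has no condensate. This raises a first question.
\begin{equation}\tag{Q-1}\label{Q1}
\textit{Does a critical gas condense, or does it blow up in infinite time, and at what rate?}
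\end{equation}
Sopik, Sire and Chavanis \cite{SSC} studied isotropic, spread-out solutions by matched
asymptotic expansions. They predicted that the chemical potential tends to zero
exponentially, with a universal rate.

The rate comes from the linearisation at $F$. Set
\[
\omega:=h(F)=\frac1{4\sinh^2(|v|^2/4)},
\]
and let $\lambda$ be the optimal constant in the \emph{Hardy--Poincar\'e inequality}
\begin{equation}\label{HP}
\lambda\int\psi^2\,\omega\,dv\le\int|\nabla\psi|^2\,\omega\,dv,
\qquad\psi\in C_c^\infty(\R^3\setminus\{0\}).
\end{equation}
We show in Lemma~\ref{lem:HP} that $1<\lambda<1.43$, and that the ground state $\phi>0$
is radial, increasing and unbounded, with $\phi(0)=0$. We normalise it by
$\int\phi^2\omega=\int\phi\,\omega$. For a solution of mass $M\ge M_c$ we define
\begin{equation}\label{kappa}
\kappa=\kappa(f_0):=\lim_{t\to\infty}e^{\lambda t}\int\big(f(t)-F\big)\phi\,dv .
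\end{equation}
The limit exists and is finite by Proposition~\ref{prop:main}. Below, $\nu>0$ is a
universal constant. Our answer to \eqref{Q1} is the following.

\begin{theo}[Dynamics at the critical mass]\label{T1}
Let $f_0\in\G$ have mass $M_c$. Then $\|f(t)-F\|_1+a(t)=O(e^{-\lambda t})$ as
$t\to\infty$, and the following holds.
\begin{enumerate}
\item[(i)] If $\kappa>0$, then for all large $t$ we have $a(t)=0$ and $f(t)$ is smooth
on $\R^3$. With $\theta(t):=\kappa^2e^{-2\lambda t}/(32\pi^4)$,
\begin{equation}\label{growup}
\Big\|\frac{f(t)-F_{\theta(t)}}{1+F_{\theta(t)}}\Big\|_\infty\longrightarrow0,
\qquad\text{and so}\qquad
\|f(t)\|_\infty=\frac{32\pi^4+o(1)}{\kappa^2}\,e^{2\lambda t}.
\end{equation}
\item[(ii)] If $\kappa<0$, then $a(t)=|\kappa|e^{-\lambda t}+O(e^{-(\lambda+\nu)t})$ and
\begin{equation}\label{relerr}
\Big\|\frac{f(t)-F}{1+F}\Big\|_\infty=O(e^{-\lambda t}).
\end{equation}
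\item[(iii)] If $\kappa=0$, then $\|f(t)-F\|_1+a(t)=O(e^{-(\lambda+\nu)t})$.
\end{enumerate}
\end{theo}

Case (i) is the predicted scenario. The next result shows that it is one of two stable
regimes, and that together they cover generic data.

\begin{theo}[Occurrence of the three cases]\label{T2}
Consider the data in $\G$ of mass $M_c$, with the norm $\|e^{|v|^2/2}f_0\|_\infty$.
\begin{enumerate}
\item[(i)] The sets $\{\kappa>0\}$ and $\{\kappa<0\}$ are open and nonempty, and their
union is dense. The set $\{\kappa=0\}$ is nonempty.
\item[(ii)] If $\int f_0\phi\le\int F\phi$, then $\kappa<0$. This applies to all data
sufficiently concentrated near the origin.
\item[(iii)] If $f_0$ is isotropic and $\int_{B_r}f_0\le\int_{B_r}F$ for all $r>0$, then
$\kappa>0$ and the solution is bounded on $[0,t]\times\R^3$ for every $t$. This applies to
the Maxwellian $f_0=\zeta(3/2)e^{-|v|^2/2}$.
\end{enumerate}
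\end{theo}

\subsection{Supercritical masses: $M>M_c$}

Two further predictions of \cite{SSC} concern temperatures below the critical one, which
by scaling correspond to $M>M_c$. The condensate should saturate exponentially fast, and
the collapse time should diverge logarithmically at the transition.
\begin{equation}\tag{Q-2}\label{Q2}
\textit{How long does a slightly supercritical gas take to condense?}
\end{equation}

\begin{theo}[Saturation and the logarithmic law]\label{T3}
\leavevmode
\begin{enumerate}
\item[(i)] If $f_0\in\G$ has mass $M>M_c$, then \eqref{relerr} holds and
\[
a(t)=M-M_c-\kappa e^{-\lambda t}+O(e^{-(\lambda+\nu)t}).
\]
\item[(ii)] Let $f_0\in\G_A$ have mass $M_c$ and $\kappa=\kappa(f_0)>0$. Let
$f_{0,n}\in\G_A$ have masses $M_n>M_c$ and converge to $f_0$ in $L^1$. Then the
condensation times $T_n:=\sup\{t:a_n(t)=0\}$ satisfy
\begin{equation}\label{loglaw}
T_n=\frac1\lambda\log\frac{\kappa}{M_n-M_c}+o(1).
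\end{equation}
If the solution with datum $f_0$ is bounded on bounded time intervals, then the first
blow-up times of the solutions $f_n$ also satisfy \eqref{loglaw}.
\end{enumerate}
\end{theo}

\begin{rem}
By Theorem~\ref{T2}(iii), both parts of Theorem~\ref{T3}(ii) apply to the Maxwellians
$ce^{-|v|^2/2}$ as $c\downarrow\zeta(3/2)$. What we confirm from \cite{SSC} is the form of
the laws. We make no comparison with the numerical constants given there.
\end{rem}

\noindent\emph{The method.} We adapt the entropy method that Bonforte, Chlebicka and
Simonov \cite{BCS} developed for the fast $p$-Laplace equation, building on \cite{BBDGV}.
It does not need displacement convexity, which is not available here because the mobility
$h$ is convex. We keep three of its ingredients. Barriers and interior estimates turn an
integral bound into a bound on the relative error. A small relative error makes the flow
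a perturbation of its linearisation, which is governed by a Hardy--Poincar\'e inequality.
Feeding the resulting decay back into the error terms gives the endpoint rate.

The new difficulty is that in Theorem~\ref{T1}(i) the relative error with respect to $F$
\emph{never} becomes small: it is of order one in a core of radius $e^{-\lambda t}$. We
therefore run the entropy method outside a shrinking ball, and show separately that the
core is described by a single length $\ell(t)$. Conservation of mass links the two regions
through
\begin{equation}\label{match}
a(t)-4\pi^2\ell(t)=M-M_c-\kappa e^{-\lambda t}+O(e^{-(\lambda+\nu)t}),
\qquad a,\ell\ge0,\quad a\,\ell=0 .
\end{equation}

\noindent\emph{Related results.} The closest rigorous works are \cite{Hopf} and its
one-dimensional precursor \cite{CHR}. From them we take the idea of reading the
singularity off a first-order ODE, using a Lipschitz bound in time. To use it without
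symmetry we add an estimate based on reflections and Kato's inequality
(Lemma~\ref{lem:ang}). Exponential relaxation was observed numerically in \cite{CHW}.
The proofs of exponential decay that we know of, such as \cite{CRS,CCLR,NS,APT}, concern
bounded equilibria. We know of no earlier proof of infinite-time blow-up for \eqref{KQ}.
Grow-up towards a singular steady state at a rate set by an eigenvalue is known for
one-dimensional and radial problems \cite{DGLV,SV}. For the Keller--Segel equation the
analogue of \eqref{Q1} was recently answered in \cite{BC}.

\medskip
\noindent{\bf Organization.} Section~\ref{sec:pre} collects background material, and
Section~\ref{sec:core} describes the core. The relative error is estimated in
Section~\ref{sec:rel}, and \eqref{match} is proved in Section~\ref{sec:rate}.
Sections~\ref{sec:T13} and~\ref{sec:T2} contain the proofs of the theorems, and
Section~\ref{sec:open} lists what remains open. The spectral facts are proved in the Appendix.

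\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

We write $r=|v|$ and $w:=f-F$. The mean of $g$ on the sphere of radius $r$ is $\bar g(r)$,
and $\osc[g](r)$ is the mean of $|g(v)-g(v')|$ over pairs of points of that sphere. Unless
stated otherwise, constants $C,K$ and times $T,T_i$ depend only on $A$, where $f_0\in\G_A$.
With $b:=1+2F=\coth(r^2/4)$ we have $\nabla\omega=-b\,\omega\,v$. Put
\[
Lz:=\dv\big(\omega\nabla(z/\omega)\big)=\Delta z+\dv(v\,b\,z),\qquad
L^*\psi:=\Delta\psi-b\,v\cdot\nabla\psi .
\]
Away from the origin,
\begin{equation}\label{eqw}
\partial_tw=Lw+\dv(v\,w^2).
\end{equation}
The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$, without subscript, refer to
$L^2(\omega\,dv)$. We measure the distance to $F$ by
\[
\N(t):=\|w(t)\|_1+\|w(t)/\omega\| .
\]

\subsection{Solutions, comparison and regularity}\label{sec:sol}

Fix a smooth nondecreasing function $\eta$ with $\eta(s)=s$ on $[0,1]$, $\eta$ constant on
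$[2,\infty)$, and $\eta(s)/s$ nonincreasing. Let
$h_\ve(s):=s(1+\ve^{-1}\eta(\ve s))\le h(s)$. Let $f_\ve$ be the global solution of
\eqref{KQ} with $h_\ve$ in place of $h$. It is smooth for $t>0$ and conserves mass. By
Kato's inequality, this regularised flow preserves order and is an $L^1$-contraction.
We quote the following result.

\begin{prop}[{\cite[Propositions 1.1 and 1.6, Remark 1.8(a)]{Hopf}}]\label{prop:H}
Let $f_0\in\G$ have mass $M>0$. Along a subsequence, $f_\ve$ converges in
$C^{1,2}_{\rm loc}((0,\infty)\times(\R^3\setminus\{0\}))$ to a positive classical solution
$f$, and as a measure to $f(t)\,dv+a(t)\delta_0$, where $a(t)=M-\int f(t)\ge0$. Moreover
$\sup_{t,v}|v|^2f<\infty$ and
\begin{equation}\label{diss}
\int_0^\infty\!\!\int\frac{|\nabla f+v\,h(f)|^2}{h(f)}\,dv\,dt<\infty .
\end{equation}
\end{prop}

By $L^1$-contraction and a diagonal argument, every sequence $\ve\to0$ has a subsequence
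along which this convergence holds for all $f_0\in\G$ at once. We fix one such
subsequence, and \emph{solution} means the corresponding limit. Our results thus apply to
every limit of the scheme.

\begin{lem}\label{lem:basic}
There is $t_0=t_0(A)\in(0,1]$ such that the following holds for data in $\G_A$ and
$\ve<1/(2A)$.
\begin{enumerate}
\item[(i)] $f\le CF$ for all $t>0$, and $f=f_\ve\le2A$ for $t\le2t_0$.
\item[(ii)] Two solutions satisfy $\|f(t)-g(t)\|_1\le\|f(s)-g(s)\|_1$ for $s\in\{0,t_0\}$
and $t\ge s$.
\item[(iii)] $\|\partial_tf_\ve(t)\|_1\le K$ for $t\ge t_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\Theta(s):=\log s-\int_0^s(\sigma^{-1}-h_\ve(\sigma)^{-1})\,d\sigma$ maps
$(0,\infty)$ increasingly onto $\R$, and $\log\frac s{1+s}\le\Theta(s)\le\log s$. Hence
$\Theta^{-1}(\log A-r^2/2)$ is a steady state of the regularised equation which lies above
$f_0$. Comparison gives
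\begin{equation}\label{tail}
\frac{f_\ve}{1+f_\ve}\le Ae^{-r^2/2}.
\end{equation}
Comparison with the solution issued from $Ae^{-r^2/2}$ and Proposition~\ref{prop:H} give
$f\le Cr^{-2}$. Together these bounds give $f\le CF$.

Comparison with the solution of $y'=3h(y)$, $y(0)=A$, gives $f_\ve\le2A$ on an interval
$[0,2t_0]$. The cutoff is inactive there, and (i) follows. Part (ii) follows from
contraction and Fatou's lemma. On $[0,2t_0]$ we have $f_\ve\le Ce^{-r^2/2}$, so interior
estimates give $\|\partial_tf_\ve(t_0)\|_1\le K$. Contraction applied to time translates
gives (iii).
\end{proof}

For $v\ne0$ set $\rho_v:=\frac14\sqrt{t_0}\min\{r,r^{-1}\}$. On the ball $B_{\rho_v}(v)$,
the functions $F$ and $\omega$ are comparable to their values at $v$. On this ball both
$z=f$ and $z=w$ solve an equation $\partial_tz=\Delta z+\dv(Bz)$ with $|B|\le C/\rho_v$.
The local maximum estimate and Schauder theory \cite{LSU} give, for $t\ge t_0$,
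\begin{equation}\label{loc}
|z(t,v)|\le C\rho_v^{-3}\sup_{t-\rho_v^2\le s\le t}\int_{B_{\rho_v}(v)}|z(s)|,
\qquad
|\partial_t^j\nabla^kf(t,v)|\le C_{j,k}\,\rho_v^{-2j-k}F(v).
\end{equation}
We apply the first bound to $w$, using the Cauchy--Schwarz inequality when $r\ge1$. This gives
\begin{equation}\label{locw}
|w(t,v)|\le C\,(r^{-3}+r^{3/2})\,e^{-r^2/4}\sup_{[t-1,t]}\N,\qquad t\ge1 .
\end{equation}

\subsection{The Hardy--Poincar\'e inequality}

Let $H$ be the completion of $C_c^\infty(\R^3\setminus\{0\})$ for the norm $\|\nabla\psi\|$.
The next lemma is proved in the Appendix.

\begin{lem}\label{lem:HP}
\leavevmode
\begin{enumerate}
\item[(i)] We have $1<\lambda<1.43$, and $2\|\psi/r\|^2\le\|\nabla\psi\|^2$ for $\psi\in H$.
\item[(ii)] There is a positive radial $\phi\in H$ with $L^*\phi=-\lambda\phi$. There is
$\lambda_2>\lambda$ such that $\lambda_2\|\psi\|^2\le\|\nabla\psi\|^2$ for all $\psi\in H$
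with $\langle\psi,\phi\rangle=0$.
\item[(iii)] We have $4\pi r^2\omega\phi'(r)=\lambda\int_{|v|>r}\omega\phi>0$, and
$\phi(r)\to\infty$ as $r\to\infty$. Moreover $\phi+r\phi'\le Cr^3$ for $r\le1$, and
$\phi+r\phi'\le Cr^{-5/2}e^{r^2/4}$ for $r\ge1$.
\end{enumerate}
\end{lem}

\section{Behaviour of solutions near the origin}\label{sec:core}

We show here that on small scales every solution is close to one of the profiles
\[
U_\ell(v):=\frac2{r^2+\ell^2},\qquad\ell\ge0 .
\]

\subsection{Control of the angular oscillation}

\begin{lem}\label{lem:ang}
For $t\ge t_0$ and $\rho>0$,
\[
\int_0^\infty\osc[f_\ve(t)]\,dr\le K,\qquad
\int_0^\rho r^3\osc[h_\ve(f_\ve(t))]\,dr\le K\rho .
\]
The same bounds hold for $f$ and $h(f)$.
\end{lem}

\begin{proof}
Fix a unit vector $n$, and let $\sigma$ be the reflection across $n^\perp$. Put
$z=f_\ve-f_\ve\circ\sigma$ and $Z=h_\ve(f_\ve)-h_\ve(f_\ve\circ\sigma)$. Since $h_\ve$ is
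increasing, Kato's inequality gives
\[
\Delta|z|+\dv(v|Z|)\ge-|\partial_tf_\ve|-|\partial_tf_\ve|\circ\sigma
\qquad\text{in }\Pi:=\{v\cdot n>0\}.
\]
We test with $\psi=(v\cdot n)/\max\{r,\rho\}$. In $\Pi$ this function satisfies
\[
0\le\psi\le1,\qquad
\Delta\psi\le-2r^{-2}\psi\,\mathbf 1_{r>\rho},\qquad
v\cdot\nabla\psi=\psi\,\mathbf 1_{r<\rho}.
\]
There are no boundary terms, because $z$ and $\psi$ vanish on $\partial\Pi$. With
$\hat v=v/r$, Lemma~\ref{lem:basic}(iii) yields
\[
\int\Big(\frac2{r^2}|z|\,\mathbf 1_{r>\rho}+\frac r\rho|Z|\,\mathbf 1_{r<\rho}\Big)
(\hat v\cdot n)_+\,dv\le K .
\]
For fixed $\hat v$, the map $n\mapsto\sigma\hat v$ sends the measure
$4(\hat v\cdot n)_+\,dn$ to the surface measure of the sphere. This is the familiar
Jacobian of hard-sphere collisions. Averaging over $n$, we get
\[
2\pi\int_\rho^\infty\osc[f_\ve]\,dr+\frac\pi\rho\int_0^\rho r^3\osc[h_\ve(f_\ve)]\,dr\le K .
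\]
This proves both bounds. They pass to the limit by Fatou's lemma.
\end{proof}

\subsection{The size of the core}

\begin{lem}\label{lem:core}
There is $r_*=r_*(A)\in(0,\sqrt{t_0}/2]$ such that for each $t\ge t_0$ there is
$\ell(t)\in[0,\infty)$ with
\begin{equation}\label{core}
\int_{B_\rho}|f(t)-U_{\ell(t)}|\,dv\le C\rho^2\quad\text{for }\rho\le r_*,
\qquad\text{and}\qquad a(t)\,\ell(t)=0 .
\end{equation}
Moreover, if $\int_{B_\rho}f(t)\le\rho$ for some $\rho\le r_*$, then $\ell(t)\ge\rho$.
\end{lem}

\begin{proof}
\emph{Step 1: an ODE.} The flux
\[
J_\ve(r):=4\pi r^2\big(\bar f_\ve'+r\,\overline{h_\ve(f_\ve)}\big)=\int_{B_r}\partial_tf_\ve
\]
is bounded by $K$, and so is its limit $J$. The bounded function $G:=r^2\bar f$ solves
\[
G'=\frac{G(2-G)}r+q,\qquad
q:=\frac J{4\pi}-rG-r^3\big(\overline{f^2}-\bar f^2\big).
\]
Since $0\le\overline{f^2}-\bar f^2\le\osc[h(f)]$, Lemma~\ref{lem:ang} gives
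$\int_0^\rho|q|\le K_1\rho$ for $\rho\le1$, with $K_1=K_1(A)$. We take $r_*\le1/(50K_1)$.

\emph{Step 2: choice of $\ell$.} Let $G_\ell:=r^2U_\ell$, which solves the ODE with $q=0$.
We claim that for a suitable $\ell$,
\begin{equation}\label{Gl}
|G-G_\ell|\le10K_1r\qquad\text{on }(0,r_*].
\end{equation}
Suppose first that $G>1$ on $(0,r_*]$. The function $y=2-G$ solves $y'=-Gy/r-q$, so
$|y(r)|\le(s/r)|y(s)|+K_1r$ for $s<r$. Letting $s\to0$ gives \eqref{Gl} with $\ell=0$.

If instead $G(r_0)=1$ for some $r_0\le r_*$, put $\ell=r_0$. If $G<1$ on $(0,r_*]$, put
$r_0=r_*$ and define $\ell>r_0$ by $G_\ell(r_0)=G(r_0)$. In both cases $\xi=G-G_\ell$ satisfies
\[
\xi'=\Big(\frac{P'}P-\frac\xi r\Big)\xi+q,\qquad\xi(r_0)=0,\qquad
P(r):=\frac{r^2}{(r^2+\ell^2)^2}.
\]
For $r\le r_*$ and $s$ between $r_0$ and $r$, we have $P(r)/P(s)\le4\min\{r/s,s/r\}^2$.
Hence, as long as $|\xi|\le1/4$ between $r_0$ and $r$,
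\[
|\xi(r)|\le4\,\Big|\int_{r_0}^r\min\{r/s,s/r\}^{7/4}|q(s)|\,ds\Big|\le10K_1r\le\tfrac15 .
\]
Here we used $\int_r^{r_0}s^{-7/4}|q|\le\frac73K_1r^{-3/4}$ when $r<r_0$. By continuity,
\eqref{Gl} follows.

Lemma~\ref{lem:ang} gives $\int_{B_\rho}|f-\bar f|\le4\pi K\rho^2$. With \eqref{Gl}, this
proves the inequality in \eqref{core}. If $\ell\le\rho$, then
$\int_{B_\rho}U_\ell\ge8\pi(1-\pi/4)\rho>5\rho$. So the last assertion holds once we
decrease $r_*$ to have $Cr_*\le4$.

\emph{Step 3: if $\ell>0$ then $a=0$.} By Markov's inequality, $f_\ve\le2\bar f_\ve$ on at
least half of each sphere. Comparing with the points of that half gives
$\overline{h_\ve(f_\ve)}\le h(2\bar f_\ve)+2\osc[h_\ve(f_\ve)]$. Thus
$G^\ve:=r^2\bar f_\ve$ satisfies
\[
(G^\ve)'\ge\frac{G^\ve}r\,(2-2r^2-4G^\ve)-K-2r^3\osc[h_\ve(f_\ve)].
\]
Since $\ell>0$, \eqref{Gl} gives $G(r)\to0$ as $r\to0$. Choose $r_1\le1/2$ with
$G(r_1)<1/8$ and $3Kr_1<1/8$. For small $\ve$ we have $G^\ve(r_1)<1/8$. The first term on
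the right is nonnegative as long as $G^\ve\le1/4$. Integrating inwards from $r_1$, we find
$G^\ve<1/4$ on $(0,r_1]$. Hence $\int_{B_\rho}f_\ve(t)\le\pi\rho$ for $\rho\le r_1$.

By \eqref{tail} and local uniform convergence, $\int_{B_\rho}f_\ve(t)\to\mu_t(B_\rho)$.
Therefore $a(t)\le\pi\rho$ for all small $\rho$.
\end{proof}

\begin{lem}\label{lem:reg}
Suppose that $0<\ell_0\le r_*$ and that $\ell\ge\ell_0$ on
$[t_1-\ell_0^2,t_1]\subset[t_0,\infty)$. Then
$g(s,y):=\ell_0^2f(t_1+\ell_0^2s,\ell_0y)$ is smooth on $[-\frac12,0]\times B_{1/4}$, with
$|g|+|\nabla g|\le C$ there. In particular, if $\inf_{[t_0,t_1]}\ell>0$, then $f$ is
bounded on $[0,t_1]\times\R^3$.
\end{lem}

\begin{proof}
By \eqref{core}, $\int_{B_\rho}g(s)\le C\rho^2$ for $\rho\le1$ and $s\in[-1,0]$. Then
\eqref{loc} gives $g\le C/|y|$ on $[-\frac34,0]\times B_{1/2}$. So the drift
$B=y(\ell_0^2+g)$ is bounded there.

We check that $\partial_sg=\Delta g+\dv(Bg)$ holds in distributions across the origin.
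For a test function $\varphi$, use $\varphi-\varphi(0)$, cut off in $B_\rho$. The error is
$O(\rho)$ because $g\le C/|y|$. The constant $\varphi(0)$ contributes nothing, because
$a=0$ and so $\int g$ is constant.

Now $g$ is locally in $L^\infty_sL^2_y$ and $B$ is bounded. Finitely many applications of
the interior $L^p$ estimates for the heat operator show that $g$ is bounded and H\"older
continuous. Schauder estimates conclude the proof.
\end{proof}

\subsection{Convergence without a rate}

The convergence theorem of \cite{Hopf} is for isotropic data, so we need a substitute.

\begin{lem}\label{lem:qual}
As $t\to\infty$, $\N(t)\to0$ uniformly over data in $\G_A$ of mass $M\ge M_c$.
\end{lem}

\begin{proof}
Fix one datum. By \eqref{diss} and \eqref{loc}, $\nabla f+vh(f)\to0$ locally uniformly in
$\R^3\setminus\{0\}$. Since $f\le CF$, every sequence of times tending to infinity has a
subsequence $t_n$ along which $f(t_n)\to F_\theta$ in $L^1$. Here $\theta\in[0,\infty]$,
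with $F_\infty=0$.

Suppose that $\theta>0$. Then $\int_{B_\rho}f(t_n)\le\rho$ for some small $\rho$ and all
large $n$. Lemma~\ref{lem:core} gives $a(t_n)=0$, so $M=\int F_\theta<M_c$. This is a
contradiction, and hence $\|w(t)\|_1\to0$.

The functions $f(t_0)$ form a totally bounded subset of $L^1$. By
Lemma~\ref{lem:basic}(ii), the convergence is therefore uniform. Finally,
$\|w/\omega\|^2\le C\|w\|_1$ because $|w|\le CF\le C\omega$.
\end{proof}

From now on we assume $M\ge M_c$.

\section{From an integral bound to the relative error}\label{sec:rel}

We first replace $\N$ by a slowly varying majorant. Let $\delta_*=\delta_*(A)\le1/8$ be
the constant fixed in the next proof. Choose $T_1\ge2$ such that $\N\le\delta_*$ on
$[T_1-1,\infty)$, and set
\begin{equation}\label{delta}
\delta(t):=\max\Big\{\delta_*e^{-2(t-T_1)},\ \sup_{s\ge T_1}e^{-2(t-s)_+}\N(s)\Big\},
\qquad t\ge T_1 .
\end{equation}
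The function $\delta$ is Lipschitz and satisfies
\[
\delta(T_1)=\delta_*,\qquad-2\delta\le\delta'\le0,\qquad
\N(t)\le\delta(t),\qquad\sup_{[t-1,t]}\N\le e^2\delta(t).
\]
By Lemma~\ref{lem:qual}, $\delta(t)\to0$ uniformly in the datum.

\begin{prop}\label{prop:rel}
For $t\ge T_1$,
\begin{equation}\label{rel}
|w|\le\frac C{r^2}\Big[\Big(\frac\delta r\Big)^{3/2}+\delta\Big]\quad\text{for }r\le1,
\qquad
|w|\le C\delta\,r^{3/2}e^{-r^2/4}\quad\text{for }r\ge1 .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{locw}, the second bound holds, and $r^3|w|\le C_1\delta$ for $r\le1$. The
constant $C_1\ge1$ does not depend on $\delta_*$. It remains to improve this estimate for
small $r$.

Since $b=4r^{-2}+O(r^2)$, we have
$Lr^{-\alpha}=[(\alpha-1)(\alpha-4)+O(r^4)]\,r^{-\alpha-2}$. Hence there is
$\rho_0\le6^{-1/2}$ such that every function
$\Psi=c_1(t)r^{-7/2}+c_2(t)r^{-2}$ with $c_1,c_2\ge0$ satisfies
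\[
L\Psi\le-r^{-2}\Psi,\qquad|\dv(v\Psi^2)|\le4\Psi^2\qquad\text{for }r\le\rho_0 .
\]
Consequently,
\begin{equation}\label{barrier}
\begin{gathered}
\text{$\Psi$ is a supersolution and $-\Psi$ a subsolution of \eqref{eqw}}\\
\text{wherever }r\le\rho_0,\quad r^2\Psi\le\tfrac18,\quad\partial_t\Psi\ge-3\Psi .
\end{gathered}
\end{equation}
Set $R=32C_1$ and $\delta_*=\rho_0/(2R)$. On the region $t\ge T_1$,
$R\delta(t)\le r\le\rho_0$, take
\[
\Psi=\frac1{16r^2}\Big[\Big(\frac{R\delta}r\Big)^{3/2}+\frac\delta{\delta_*}\Big].
\]
The conditions in \eqref{barrier} hold. At $r=R\delta$, and also at $t=T_1$, we have
$r^2|w|\le\frac1{32}$ and $r^2\Psi\ge\frac1{16}$. At $r=\rho_0$ we have
$r^2|w|\le\delta/(64\delta_*)<r^2\Psi$. Thus $|w|<\Psi$ on the parabolic boundary.

By Kato's inequality, the integral of $(\pm w-\Psi)_+$ over the region at time $t$ is
nonincreasing. It therefore vanishes, and $|w|\le\Psi$ in the region. For $r\le R\delta$
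the claim follows from $|w|\le CF$. For $\rho_0\le r\le1$ it follows from
$r^3|w|\le C_1\delta$.
\end{proof}

\section{Convergence with the sharp rate}\label{sec:rate}

\subsection{The linearised entropy outside the core}

By \eqref{rel}, the relative error $|w|/(1+F)$ is $O(\delta)$ outside the ball of radius
$\varrho:=\delta^{1/3}$. Let $\chi=\chi_0(r/\varrho(t))$, where $\chi_0$ is smooth,
$0\le\chi_0\le1$, $\chi_0=0$ on $[0,1]$, and $\chi_0=1$ on $[2,\infty)$. Define
\[
u:=\frac{\chi w}\omega,\qquad X:=\langle u,\phi\rangle,\qquad
u^\perp:=u-X\frac\phi{\|\phi\|^2}.
\]
The quantities $\|u\|^2$ and $\|\nabla u\|^2$ are the truncated linearised entropy and
Fisher information. By \eqref{loc}, $u(t)\in H$, and $t\mapsto u(t)$ is locally Lipschitz
with values in $L^2(\omega\,dv)$. Also $\|u\|\le\delta$. We fix
$\lambda'\in(\lambda,\lambda_2)$.

\begin{lem}\label{lem:ent}
For almost every $t\ge T_1$,
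\begin{equation}\label{ent}
|X'+\lambda X|\le C\delta^{7/6},\qquad
\frac d{dt}\|u^\perp\|^2\le-2\lambda'\|u^\perp\|^2+C\delta^{7/3}.
\end{equation}
\end{lem}

\begin{proof}
For $\psi\in H$, put
$\mathcal R(\psi):=\langle\partial_tu,\psi\rangle+\langle\nabla u,\nabla\psi\rangle$.
Using \eqref{eqw} and integrating by parts, we find
\[
\mathcal R(\psi)=\int w\psi\,(\partial_t\chi+L^*\chi)
+2\int w\,\nabla\chi\cdot\nabla\psi-\int w^2\,v\cdot\nabla(\chi\psi).
\]
The first two integrands are supported in the annulus $\varrho\le r\le2\varrho$. There
\[
|\partial_t\chi+L^*\chi|\le C\varrho^{-2},\qquad|\nabla\chi|\le C\varrho^{-1},\qquad
|w|\omega^{-1/2}\le C\delta .
\]
The annulus has volume $C\varrho^3$. By the Cauchy--Schwarz inequality and
Lemma~\ref{lem:HP}(i), these two terms are bounded by $C\delta\varrho^{1/2}\|\nabla\psi\|$.

For the third term, Lemma~\ref{lem:HP}(i) gives $\|\nabla(\chi\psi)\|\le C\|\nabla\psi\|$.
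By \eqref{rel}, the function $rw^2\omega^{-1/2}$ is at most $C\delta^2/r$ for
$\varrho\le r\le1$, and at most $C\delta^2r^4e^{-r^2/4}$ for $r\ge1$. Its norm in
$L^2(\{r>\varrho\},dv)$ is therefore $O(\delta^2)$. Altogether,
\[
|\mathcal R(\psi)|\le C\delta^{7/6}\|\nabla\psi\| .
\]
Taking $\psi=\phi$ gives the first claim. Taking $\psi=u^\perp$ gives
\[
\frac12\frac d{dt}\|u^\perp\|^2\le-\|\nabla u^\perp\|^2+C\delta^{7/6}\|\nabla u^\perp\| .
\]
Young's inequality and Lemma~\ref{lem:HP}(ii) give the second claim.
\end{proof}

\subsection{The balance of mass}

The truncated entropy does not see the core. We recover the core from conservation of mass.

\begin{lem}\label{lem:mass}
There is $T_2\ge T_1$ such that for $t\ge T_2$ and $2\delta^{1/3}\le\rho\le1$,
\begin{gather}
\Big|a-4\pi^2\ell-(M-M_c)+\int_{r>\rho}w\Big|\le C(\rho+\delta^{1/6})\delta,\label{mb}\\
\N\le C\rho^{-1/2}\|u\|+C(\rho+\delta^{1/6})\delta.\label{close}
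\end{gather}
\end{lem}

\begin{proof}
Let $r_1=\delta^{3/5}$, which is at most $r_*$ for large $t$. Since $F-U_0$ is bounded,
\eqref{core} gives
\[
\int_{B_{r_1}}|w+(U_0-U_\ell)|\le C\delta^{6/5},\qquad\text{while}\qquad
\int_{B_{r_1}}(U_0-U_\ell)=8\pi\ell\arctan\frac{r_1}\ell .
\]
The last quantity is at least $2\pi^2\min\{\ell,r_1\}$, and $\|w\|_1\le\delta$. Hence
$\ell\le C\delta$ for large $t$. That quantity then differs from $4\pi^2\ell$ by at most
$8\pi\ell^2/r_1\le C\delta^{7/5}$. Therefore
\[
\Big|\int_{B_{r_1}}w+4\pi^2\ell\Big|\le C\delta^{6/5},\qquad
\int_{B_{r_1}}|w|\le4\pi^2\ell+C\delta^{6/5}.
\]
In the intermediate region, \eqref{rel} gives
\[
\int_{r_1<r<\rho}|w|\le C(\delta^{3/2}r_1^{-1/2}+\delta\rho)=C(\delta^{6/5}+\delta\rho).
\]
Since $M-M_c=a+\int w$, we obtain \eqref{mb}.

If $\ell>0$ then $a=0$. As $M\ge M_c$, \eqref{mb} shows that in every case
\[
4\pi^2\ell\le\int_{r>\rho}|w|+C(\rho+\delta^{1/6})\delta .
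\]
Moreover,
\[
\int_{r>\rho}|w|\le\|u\|\Big(\int_{r>\rho}\omega\Big)^{1/2}\le C\rho^{-1/2}\|u\| .
\]
These estimates bound $\|w\|_1$ by the right-hand side of \eqref{close}. Finally, since
$r^3|w|\le C\delta$ for $r\le1$,
\[
\|(1-\chi)w/\omega\|^2\le C\|w\|_1\sup_{r\le2\varrho}r^4|w|\le C\delta^{7/3}.
\]
This bounds $\|w/\omega\|$ and completes the proof of \eqref{close}.
\end{proof}

\subsection{The rate and the matching law}

\begin{prop}\label{prop:main}
There is a universal $\nu>0$ with the following property. For $f_0\in\G_A$ with $M\ge M_c$,
the limit \eqref{kappa} exists, and for $t\ge T$,
\begin{gather}
\N(t)\le\delta(t)\le Ce^{-\lambda t},\label{rate}\\
\Big|\int w\phi-\kappa e^{-\lambda t}\Big|
+\Big|a-4\pi^2\ell-(M-M_c)+\kappa e^{-\lambda t}\Big|\le Ce^{-(\lambda+\nu)t}.\label{final}
\end{gather}
If $\kappa=0$, then $\N(t)\le Ce^{-(\lambda+\nu)t}$. On this set of data, $\kappa$ is
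continuous for the $L^1$ norm.
\end{prop}

\begin{proof}
\emph{Step 1: the entropy controls $\delta$.} In \eqref{close}, first fix $\rho$ small and
then $T_3$ large, so that $\N\le C\|u\|+\delta/2$ for $t\ge T_3$. For $t\ge\tau\ge T_3$, set
\[
\mathcal Mg(t):=\sup_{s\ge\tau}e^{-2(t-s)_+}g(s).
\]
We have $\mathcal Mg=g$ whenever $-2g\le g'\le0$, and in particular
$\mathcal M\delta=\delta$. By \eqref{delta},
$\delta(t)\le\max\{\delta(\tau)e^{-2(t-\tau)},\mathcal M\N(t)\}$. Absorbing the term
$\delta/2$, we obtain
\begin{equation}\label{absorb}
\delta(t)\le\delta(\tau)e^{-2(t-\tau)}+C\,\mathcal M\big(\|u\|\big)(t).
\end{equation}

\emph{Step 2: a rate below $\lambda$.} Let $\beta=\frac9{10}\lambda$. For $S>0$ put
$g(t)=e^{-\beta\min\{t-\tau,S\}}$ and $Z=\sup_{t\ge\tau}\delta/g$, which is finite. Then
$\delta^{7/6}\le\delta(\tau)^{1/6}Zg$, and $g(s)\le e^{\beta(t-s)}g(t)$ for $s\le t$.
Integrating \eqref{ent} from $\tau$ gives
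\[
\|u(t)\|\le C\big(\delta(\tau)+\delta(\tau)^{1/6}Z\big)g(t).
\]
By \eqref{absorb}, $Z\le C_2\delta(\tau)+C_2\delta(\tau)^{1/6}Z$, with $C_2$ independent of
$\tau$ and $S$. Choose $\tau=\tau(A)$ with $C_2\delta(\tau)^{1/6}\le1/2$, and let
$S\to\infty$. We get $\delta\le Ce^{-\beta t}$.

\emph{Step 3: the endpoint.} Since $\frac76\beta>\lambda$, \eqref{ent} now gives
$\|u\|\le Ce^{-\lambda t}$. As $\lambda<2$, \eqref{absorb} gives \eqref{rate}.

Fix $\nu>0$ with $2\nu<\min\{\lambda'-\lambda,\lambda/6\}$, and use \eqref{ent} once more.
We find a number $\kappa$, with $|\kappa|\le C$, such that
\[
|X-\kappa e^{-\lambda t}|+\|u^\perp\|\le Ce^{-(\lambda+2\nu)t}.
\]
We also have $|X-\int w\phi|\le C\varrho^3\|w\|_1\le C\delta^2$. So $\kappa$ is the limit in
\eqref{kappa}, and the first term in \eqref{final} is bounded as claimed.

\emph{Step 4: matching.} Take $\rho=e^{-2\nu t}$, which exceeds $2\delta^{1/3}$ for large
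$t$. We have $\int\omega\phi=\|\phi\|^2$ by normalisation, and
$\int_{B_\rho}\omega\phi=O(\rho^2)$. Hence
\[
\int_{r>\rho}w=\int_{r>\rho}\omega u
=X\big(1+O(\rho^2)\big)+O(\rho^{-1/2}\|u^\perp\|)
=\kappa e^{-\lambda t}+O(e^{-(\lambda+\nu)t}).
\]
Inserting this in \eqref{mb} completes \eqref{final}. If $\kappa=0$, then
$\|u\|\le Ce^{-(\lambda+2\nu)t}$, and \eqref{close} with the same $\rho$ gives the bound
on $\N$.

For fixed $t$, the integral $\int w(t)\phi$ depends continuously on the datum, by
Lemma~\ref{lem:basic}(i) and (ii). By \eqref{final} the limit \eqref{kappa} is uniform in
the datum. So $\kappa$ is continuous.
\end{proof}

\section{Proofs of Theorems~\ref{T1} and~\ref{T3}}\label{sec:T13}

In this section, constants and times may depend on $f_0$.

\begin{proof}[Proof of Theorem~\ref{T1}]
Since $a=-\int w$, the general bound and part (iii) are contained in
Proposition~\ref{prop:main}.

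(i) Since $a\ge0$ and $a\ell=0$, \eqref{final} shows that for large $t$
\[
a(t)=0,\qquad\ell(t)=\frac{\kappa+o(1)}{4\pi^2}\,e^{-\lambda t}.
\]
Thus $\theta(t)\sim\ell(t)^2/2$. Lemma~\ref{lem:reg} applies with $t_1=t$ and
$\ell_0=\ell(t)/2$, so $f(t)$ is smooth.

By that lemma and \eqref{loc}, the functions $y\mapsto\ell^2f(t,\ell y)$ are uniformly
Lipschitz on bounded sets. By \eqref{core}, their distance to $U_1$ in $L^1(B_R)$ is at most
$CR^2\ell$. Hence they converge to $U_1$ locally uniformly. The same is true of
$\ell^2F_{\theta(t)}(\ell y)$. So the quotient in \eqref{growup} tends to zero uniformly on
$\{r\le R\ell(t)\}$, for every $R$.

On $\{r\ge R\ell(t)\}$, \eqref{rel} and \eqref{rate} give
\[
\frac{|f-F|}{1+F}\le C(R^{-3/2}+e^{-\lambda t}).
\]
Since $0\le F-F_\theta\le\theta\omega$, on the same set we have
\[
\frac{|F-F_{\theta(t)}|}{1+F}\le\frac{2\theta(t)}{r^2}\le CR^{-2}.
\]
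Let $t\to\infty$ and then $R\to\infty$. This proves the first limit in \eqref{growup}. The
second follows from $\sup F_\theta=1/(e^\theta-1)$.

(ii) Now \eqref{final} forces $a(t)>0$ for large $t$. So $\ell(t)=0$, and \eqref{final} is
the claimed formula for $a$. From \eqref{core} and \eqref{loc} we get $|w|\le C/r$ for
$r\le1$. Combined with \eqref{rel}, this gives $r^2|w|\le C\delta^{3/5}$ for $r\le1$.

For $T$ large, consider $\Psi=\frac18e^{-\lambda(t-T)}r^{-2}$ on $t\ge T$, $0<r\le\rho_0$.
It satisfies the conditions in \eqref{barrier}. It exceeds $|w|$ at $t=T$, at $r=\rho_0$,
and near $r=0$, locally uniformly in time. As in Proposition~\ref{prop:rel}, it follows
that $|w|\le\Psi$. Together with \eqref{rel} for $r\ge\rho_0$, this proves \eqref{relerr}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
(i) By \eqref{final}, $a(t)>0$ for large $t$. The argument for Theorem~\ref{T1}(ii) then
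applies without change.

(ii) Let $t_n:=\lambda^{-1}\log(\kappa/(M_n-M_c))$, which tends to infinity. We have
$\kappa_n:=\kappa(f_{0,n})\to\kappa$. By \eqref{final}, uniformly in $n$,
\[
e^{\lambda t}\big(a_n(t)-4\pi^2\ell_n(t)\big)=\kappa e^{\lambda(t-t_n)}-\kappa_n+O(e^{-\nu t}).
\]
Fix $\tau>0$. For large $n$, the right-hand side is positive when $t\ge t_n+\tau$. There is
also $T_0$, independent of $n$, such that for large $n$ it is bounded above by a negative
constant on $[T_0,t_n-\tau]$. Hence $a_n>0$ after $t_n+\tau$. On $[T_0,t_n-\tau]$ we have
$a_n=0$ and $\inf\ell_n>0$. As $\tau$ is arbitrary, \eqref{loglaw} follows.

Suppose now that $f$ is bounded on $[0,T_0]\times\R^3$. Then $\int_{B_\rho}f(t)\le\rho/2$ on
$[0,T_0]$, for some $\rho\le r_*$. By Lemmas~\ref{lem:basic}(ii) and~\ref{lem:core},
$\ell_n\ge\rho$ on $[t_0,T_0]$ for large $n$. By Lemma~\ref{lem:reg}, $f_n$ is bounded up to
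time $t_n-\tau$. At time $t_n+\tau$ it is unbounded, because $\ell_n=0$ there.
\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{sec:T2}

\subsection{Concentrated data}

Test \eqref{eqw} with $\phi$. A cutoff at radius $\rho$ produces an error $O(\rho^2)$,
because $|w|\le Cr^{-2}$ and $\phi+r\phi'\le Cr^3$. The terms at infinity vanish by
Lemma~\ref{lem:HP}(iii). Thus
\[
\frac d{dt}\int w\phi=-\lambda\int w\phi-\int w^2\,r\phi',
\]
and therefore
\begin{equation}\label{kform}
\kappa=\int(f_0-F)\phi\,dv-\int_0^\infty e^{\lambda t}\int w^2\,r\phi'\,dv\,dt .
\end{equation}
The last integral is positive, since $\phi'>0$ and $f$ is bounded for small times. This
proves (ii). Data supported in a small ball satisfy its hypothesis, because $\phi(0)=0$.

\subsection{Spread-out isotropic data}

Let $f_0$ be as in (iii). For $\theta\ge0$, the function
$D^\ve_\theta(t,r):=\int_{B_r}(F_\theta-f_\ve(t))$ solves
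\[
\partial_tD^\ve_\theta=(D^\ve_\theta)''-\frac2r(D^\ve_\theta)'
+4\pi r^3\big(h(F_\theta)-h_\ve(f_\ve)\big).
\]
At a critical point in $r$ we have $f_\ve=F_\theta$, so the last term is nonnegative there.
Hence $D^\ve_\theta$ obeys the minimum principle.

The function $D^\ve_0$ vanishes at $r=0$ and at infinity, and is nonnegative at $t=0$. So
$D^\ve_0\ge0$. Its limit $D(t,r)=\int_{|v|>r}w(t)\ge0$ solves
\[
\partial_tD=\mathcal LD+rwD',\qquad
\mathcal LD:=p^{-1}(pD')',\qquad p:=\frac1{r^2\omega}.
\]
By the strong maximum principle, $D>0$ for $t,r>0$.

\emph{Boundedness.} Fix $t_1>t_0$. Take $\rho$ so small that $F_\theta\ge2A$ in $B_\rho$
for all $\theta\le\rho^2$. Since $\min_{[t_0,t_1]}D(\cdot,\rho)>0$, we can choose
$\theta\in(0,\rho^2]$ such that $D^\ve_\theta(\cdot,\rho)\ge0$ on $[t_0,t_1]$ for all small
$\ve$. The minimum principle on $[t_0,t_1]\times[0,\rho]$ gives
\[
\int_{B_r}f(t)\le\int_{B_r}F_\theta\le C_\theta r^3,\qquad r\le\rho .
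\]
By Lemmas~\ref{lem:core} and~\ref{lem:reg}, $f$ is bounded up to time $t_1$.

\emph{Positivity of $\kappa$.} By Lemma~\ref{lem:HP}(iii), the function
$E(r):=\int_{|v|>r}\omega\phi$ satisfies $\mathcal LE=-\lambda E$. The function $pE^2$ is
integrable on $(0,\infty)$ and is $O(r^2)$ at the origin. For a cutoff $\vartheta$,
\[
\int p\,|(\vartheta E)'|^2\,dr=\lambda\int p\,\vartheta^2E^2\,dr+\int p\,E^2|\vartheta'|^2\,dr,
\]
and the last term can be made arbitrarily small as $\vartheta\to1$. So there is a compact
interval $I\subset(0,\infty)$ on which the first Dirichlet eigenvalue $\lambda_I$ of
$-\mathcal L$ is less than $\lambda+\nu$. Let $\psi>0$ be the corresponding eigenfunction.

Choose $s>1$ and $\Lambda$ with $s\lambda_I<\Lambda<\lambda+\nu$, and put
$\underline D=c\,e^{-\Lambda t}\psi^s$. In the interior of $I$,
\begin{align*}
\frac{\partial_t\underline D-\mathcal L\underline D-rw\underline D'}{\underline D}
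&=-\Lambda+s\lambda_I-s(s-1)\Big(\frac{\psi'}\psi\Big)^2-srw\frac{\psi'}\psi\\
&\le-\Lambda+s\lambda_I+\frac{s\,r^2w^2}{4(s-1)}.
\end{align*}
This is negative for large $t$, because $w\to0$ uniformly on $I$. For small $c>0$,
comparison gives $D\ge\underline D$ on $I$ at all large times. Consequently,
\[
\int w\phi\,dv=\int_0^\infty D\phi'\,dr\ge c'e^{-\Lambda t}
\]
with $c'>0$. By \eqref{final}, this is possible only if $\kappa>0$.

For the Maxwellian, $F/f_0$ is decreasing. So $F-f_0$ changes sign once, from positive to
negative, and it has zero integral. The hypothesis of (iii) therefore holds.

\subsection{Generic data}

The sets $\{\kappa>0\}$ and $\{\kappa<0\}$ are open by Proposition~\ref{prop:main}, and
nonempty by (ii) and (iii). The critical data form a convex set, so $\kappa$ also takes the
value zero.

To prove density, let $f_0,g_0\in\G_A$ be critical data with $\kappa(f_0)=\kappa(g_0)=0$.
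By Proposition~\ref{prop:main}, \eqref{locw} and Lemma~\ref{lem:HP}(iii),
\[
\big\|(|f(t)-F|+|g(t)-F|)\,r\phi'\big\|_\infty\le Ce^{-(\lambda+\nu)t},\qquad t>0 .
\]
For bounded times this bound follows from $f,g\le CF$. Subtract the two identities
\eqref{kform} and use Lemma~\ref{lem:basic}(ii). We obtain
\begin{equation}\label{cone}
\Big|\int(f_0-g_0)\phi\Big|\le C(A)\,\|f_0-g_0\|_1 .
\end{equation}

Now let $f_0\in\G_A$ be any critical datum. Since $\phi(r)\to\infty$, there is a bounded,
compactly supported $k\ge0$ of mass $M_c$ such that
\[
\int(k-f_0)\phi>2M_c\,C(A+1),
\]
where $C(A+1)$ is the constant in \eqref{cone} for the class $\G_{A+1}$. For small
$s\ge0$, the critical data $(1-s)f_0+sk$ belong to $\G_{A+1}$. They converge to $f_0$ in
norm as $s\to0$. Any two of them violate \eqref{cone}, so $\kappa$ vanishes on at most one
of them. This proves (i). \qed

\section{Comments and open problems}\label{sec:open}

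We have answered \eqref{Q1} for an open and dense set of data in $\G$, and \eqref{Q2} near
every critical datum with $\kappa>0$. The following points are not settled here.
\begin{enumerate}
\item[(i)] On the threshold $\{\kappa=0\}$ we prove faster decay, but we do not decide
whether a condensate is present at large times. Higher eigenvalues of $-L^*$ should govern
this case.
\item[(ii)] A logarithmic law for the equilibration time as $M\uparrow M_c$ is also
predicted in \cite{SSC}. Our proof of \eqref{close} uses $M\ge M_c$, so we do not obtain it.
\item[(iii)] The Gaussian bound on $f_0$ makes the linearised entropy finite. We do not know
the weakest decay assumption under which Theorem~\ref{T1} holds.
\end{enumerate}

\section*{Appendix: proof of Lemma~\ref{lem:HP}}

Put $z=r^2/4$. For $\psi\in C_c^\infty(\R^3\setminus\{0\})$, expanding
$\|r^2\nabla(\psi/r^2)\|^2\ge0$ gives
\[
\|\nabla\psi\|^2\ge\int\frac{-L^*r^2}{r^2}\,\psi^2\omega
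=\int\Big(2\coth z-\frac3{2z}\Big)\psi^2\omega .
\]
Since $\coth^2z\ge z^{-2}+\frac23$, the bracket is at least $\frac1{2z}=2r^{-2}$. It is also
at least $\sqrt{7/6}>1$. The function $r^{5/2}$ belongs to $H$. Using
$\omega=\sum_{n\ge1}ne^{-nr^2/2}$, one finds that its Rayleigh quotient is
\[
\frac{25\,\zeta(2)}{24\,\zeta(3)}<1.43 .
\]
This proves (i).

Multiplication by $\sqrt\omega$ conjugates $-L^*$ to $-\Delta+W$ on $\R^3\setminus\{0\}$, where
\[
W=\frac{r^2}4(2b^2-1)-\frac32b .
\]
This potential tends to $+\infty$ at the origin and at infinity, so the spectrum is
discrete. The domain is connected, so the ground state is simple and positive, and hence
radial. This proves (ii).

The radial equation is $(r^2\omega\phi')'=-\lambda r^2\omega\phi$. It has a regular singular
point at $r=0$, with exponents $0$ and $3$. Square integrability excludes the exponent $0$,
which gives the bound near the origin. At infinity $r^2\omega\phi'$ has a limit, and this
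limit is zero because $\|\nabla\phi\|<\infty$. This gives the formula for $\phi'$.

For $r\ge1$, the Cauchy--Schwarz inequality in that formula gives
$\phi'\le Cr^{-3/2}e^{r^2/4}$, and hence $\phi\le Cr^{-5/2}e^{r^2/4}$. Inserting this bound
in the formula gives $\phi'\le Cr^{-7/2}e^{r^2/4}$. Finally, since $\phi$ is increasing, the
same formula gives $\phi'\ge c\,\phi/r$ for $r\ge1$. So $\phi$ is unbounded. \qed

\begin{thebibliography}{99}\small
\bibitem{APT} A. Arnold, M. Pirner, G. Toshpulatov, Long time behavior of Fokker--Planck
equations for bosons and fermions, arXiv:2601.17594.
\bibitem{BGT} N. Ben Abdallah, I. M. Gamba, G. Toscani, On the minimization problem of
sub-linear convex functionals, \emph{Kinet. Relat. Models} 4 (2011).
\bibitem{BBDGV} A. Blanchet, M. Bonforte, J. Dolbeault, G. Grillo, J. L. V\'azquez,
Asymptotics of the fast diffusion equation via entropy estimates,
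\emph{Arch. Ration. Mech. Anal.} 191 (2009).
\bibitem{BCS} M. Bonforte, I. Chlebicka, N. Simonov, Refined asymptotics for the Cauchy
problem for the fast $p$-Laplace evolution equation, arXiv preprint, 2024.
\bibitem{BC} F. Buseghin, C. Collot, Determination of the long-time dynamics for the 2D
Keller--Segel equation at critical mass, arXiv:2606.20866.
\bibitem{CCLR} J. A. Ca\~nizo, J. A. Carrillo, P. Lauren\c cot, J. Rosado, The
Fokker--Planck equation for bosons in 2D: well-posedness and asymptotic behavior,
\emph{Nonlinear Anal.} 137 (2016).
\bibitem{CHR} J. A. Carrillo, K. Hopf, J. L. Rodrigo, On the singularity formation and
relaxation to equilibrium in 1D Fokker--Planck model with superlinear drift,
\emph{Adv. Math.} 360 (2020).
\bibitem{CHW} J. A. Carrillo, K. Hopf, M.-T. Wolfram, Numerical study of Bose--Einstein
condensation in the Kaniadakis--Quarati model for bosons,
\emph{Kinet. Relat. Models} 13 (2020).
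\bibitem{CRS} J. A. Carrillo, J. Rosado, F. Salvarani, 1D nonlinear Fokker--Planck
equations for fermions and bosons, \emph{Appl. Math. Lett.} 21 (2008).
\bibitem{DGLV} J. W. Dold, V. A. Galaktionov, A. A. Lacey, J. L. V\'azquez, Rate of approach
to a singular steady state in quasilinear reaction-diffusion equations,
\emph{Ann. Scuola Norm. Sup. Pisa} 26 (1998).
\bibitem{Hopf} K. Hopf, Singularities in $L^1$-supercritical Fokker--Planck equations: a
qualitative analysis, \emph{Ann. Inst. H. Poincar\'e C} 41 (2024). Statements are numbered
as in arXiv:2107.08531.
\bibitem{KQ} G. Kaniadakis, P. Quarati, Classical model of bosons and fermions,
\emph{Phys. Rev. E} 49 (1994).
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva,
\emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.
\bibitem{NS} L. Neumann, C. Sparber, Stability of steady states in kinetic Fokker--Planck
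equations for bosons and fermions, \emph{Commun. Math. Sci.} 5 (2007).
\bibitem{SSC} J. Sopik, C. Sire, P.-H. Chavanis, Dynamics of the Bose--Einstein
condensation: analogy with the collapse dynamics of a classical self-gravitating Brownian
gas, \emph{Phys. Rev. E} 74 (2006), 011112.
\bibitem{SV} Ph. Souplet, J. L. V\'azquez, Stabilization towards a singular steady state
with gradient blow-up for a diffusion-convection problem,
\emph{Discrete Contin. Dyn. Syst.} 14 (2006).
\bibitem{Tos} G. Toscani, Finite time blow up in Kaniadakis--Quarati model of
Bose--Einstein particles, \emph{Comm. Partial Differential Equations} 37 (2012).
\end{thebibliography}

\end{document}
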